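# Minimum-Weight Triangulation Has a Polynomial-Time Approximation Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *minimum-weight triangulation* (MWT) problem asks for a triangulation of a planar point set with the smallest total edge length. Mulzer and Rote proved that it is NP-hard and left open whether it has a polynomial-time approximation scheme. We give such a scheme: a deterministic algorithm finds a $(1+\varepsilon)$-approximation in time $n^{(1/\varepsilon)^{O(1)}}$. The main step shows that, in a triangulation that is optimal for suitably rounded lengths, a bounded number of long edges shields all other long edges from the short edges in any given square. We also show that the ratio $1+n^{-\gamma}$ is NP-hard to achieve, for every fixed $\gamma>0$.

## 1. Introduction

Let $S$ be a set of $n$ points in the plane with rational coordinates, not all on one line. A *triangulation* of $S$ is an inclusion-maximal set of non-crossing edges between points of $S$. We write $w(E)$ for the total Euclidean length of an edge set $E$, and OPT for the least weight $w(T)$ of a triangulation $T$. We show that OPT can be approximated within every constant factor greater than 1 in polynomial time.

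### 1.1 History of the Problem

*Exact algorithms and hardness.* The MWT problem is one of the open problems listed by Garey and Johnson [1979]. Gilbert [1979] and Klincsek [1980] solved it for simple polygons by dynamic programming. Cheng, Golin, and Tsang [1995] extended this to point sets for which a subgraph of the solution with few components is known. Mulzer and Rote [2008] proved that the general problem is NP-hard. They noted that their reduction excludes a relative error below $O(1/n^2)$, suggested that this might be improved to $O(1/(n\log n))$, and named the existence of a polynomial-time approximation scheme (PTAS) as an open problem.

*Approximations.* Plaisted and Hong [1987] obtained the ratio $O(\log n)$, and Levcopoulos and Krznaric [1998] a large constant. Yousefi and Young [2012] showed that a natural linear program has constant integrality gap. Raghvendra and Wessels [2017] achieved the ratio 21, or 14 in expectation. The best previous polynomial-time ratio is 4.575, due to Azizeddin, Mahmoudkhan, and Mohammadkhani [2026]. Remy and Steger [2009] reached $1+\varepsilon$, but in quasi-polynomial time $n^{O(\log^8 n)}$.

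### 1.2 Our Methods and Results

Our main result is a PTAS (Theorem 7.1). It needs no general position assumption, and its proof needs no computer assistance. A padding argument then strengthens the inapproximability bound of Mulzer and Rote to $1+n^{-\gamma}$ for every $\gamma>0$ (Theorem 7.2).

Several ingredients come from earlier work.

- Guessing a short local description of a near-optimal solution is the plan of Arora [1998] and, for MWT, of Remy and Steger. Shifted grids go back to Hochbaum and Maass [1985].
- Growing a maximal plane graph scale by scale, while counting its missing edges, is the approach of Raghvendra and Wessels and of Azizeddin et al. Lemma 5.1 is a relative of their edge-count bounds in which long edges may be prescribed.
- The sliding step in that lemma adapts the edge transposals of Levcopoulos and Krznaric and of Yousefi and Young.
- The exchange in Lemma 4.2 is in the spirit of the diamond test of Das and Joseph [1989].

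The main new ingredients are the rounded weights and Proposition 4.1, and the recursion that exploits them.

## 2. Overview of the Algorithm

The algorithm works at scales $t_0<t_1<\cdots$. At scale $t_j$ it builds a plane graph with edges of length at most $t_j$, and it pays a penalty proportional to $t_j$ for each edge that is still missing.

The difficulty is that a very short edge can block many long edges of a good triangulation. Small scales must therefore receive advice from large ones. Section 4 shows that little advice is needed: for each square, it suffices to name $(1/\varepsilon)^{O(1)}$ edges that must not be crossed. This number does not depend on how many larger scales there are, so all possible advice can be tried.

To make the guesses independent of each other, we cut the plane into blocks and give no new advice near their boundaries. This sacrifices an $O(\varepsilon)$ fraction of the good triangulation. Section 5 shows that the sacrificed edges can be replaced at a constant times their weight, whatever short edges have been chosen before. Section 6 puts the parts together.

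## 3. Geometric Tools

An *edge* is a segment that joins two points of $S$ and contains no third one. A *plane graph* is a set of pairwise non-crossing edges, with vertex set $S$ unless stated otherwise. All triangulations have the same number $m\le 3n$ of edges.

### 3.1 Triangulating a Comb

A *comb* on an edge $ab$ consists of *tips* $p_1,\dots,p_r\in S$, strictly on one side of the line $ab$, and points $c_1,\dots,c_r$ in this order in the interior of $ab$. With $p_0=c_0=a$ and $p_{r+1}=c_{r+1}=b$, we require that the polygons $c_ip_ip_{i+1}c_{i+1}$ are simple, have disjoint interiors, and contain no points of $S$ except $p_i$ and $p_{i+1}$. A point may occur repeatedly, though not consecutively, and its occurrences count as different tips. If a construction gives several consecutive segments from the same point to $ab$, we keep only one of them.

A function is *quasi-convex* if its sublevel sets are convex.

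**Lemma 3.1 (The Comb Lemma).** *Let $f$ be quasi-convex, with $f(a),f(b)\le f(p_i)$ for $1\le i\le r$. The comb has a triangulation whose $r-1$ diagonals can be assigned bijectively to the tips other than one tip $p^*$ of maximum $f$-value, so that both endpoints of the diagonal assigned to $p$ have $f$-value at most $f(p)$.*

*Proof.* Some tip $p_i$ of maximum $f$-value is an extreme point of the convex hull of $a$, $b$, and the tips. Indeed, $f$ attains its maximum over this hull at an extreme point. If that point is $a$ or $b$, all tips have the same value, and any extreme tip will do.

The polygon $c_{i-1}p_{i-1}p_ip_{i+1}c_{i+1}$ has an angle below $\pi$ at $p_i$, and the triangle $p_{i-1}p_ip_{i+1}$ contains none of its other corners. Hence we can cut off this triangle, which leaves a comb with one tip less. Repeat this. The tips are removed in non-increasing order of $f$, and we assign each new diagonal to the tip that is removed next. ∎

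### 3.2 Graphs with Few Components

**Proposition 3.2** (Cheng, Golin, and Tsang [1995]). *Let $H$ be a plane graph with $h$ components on a set of at most $n$ points, and let every edge have a profit. A most profitable triangulation of this set that contains $H$ can be found with $n^{O(h)}$ arithmetic operations.*

One tries all ways of connecting $H$ by $h-1$ edges, adds the convex hull, and runs the dynamic program of Gilbert and Klincsek in each face. That program works for arbitrary edge weights. The next lemma will keep $h$ small.

**Lemma 3.3.** *Let $A$ be a plane graph whose edges are longer than $t$. Let $G$ be a maximal set of edges of length at most $t$ such that $G\cup A$ is plane. If an edge $vv'$ of length at most $t/2$ crosses no edge of $A$, then $G$ contains a path from $v$ to $v'$ within distance $t$ of $vv'$.*

*Proof.* Say that $z\in S$ *sees* $e\in G$ if, for some point $c$ of $e$, the segment $zc$ has length at most $t/2$ and is not crossed by $G\cup A$. We claim that $z$ is then connected to $e$.

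Let $x$ be the endpoint of $e$ nearer to $c$. The triangle $zcx$ has diameter at most $t$. Take the convex hull of the points of $S$ in this triangle, and its boundary path from $z$ to $x$ that faces $c$. An edge of $G\cup A$ crossing this path would have to leave the triangle across $zc$ or $e$, which is impossible. By maximality the path belongs to $G$, which proves the claim.

If $vv'\notin G$, let $e_1,\dots,e_r$ be the edges of $G$ that cross it, in order. Then $v$ sees $e_1$ and $v'$ sees $e_r$. Take the piece of $vv'$ between $e_i$ and $e_{i+1}$. Slide it parallel to itself, with its ends on these two edges and in a direction in which it does not grow, until it first contains a point $z\in S$. No edge of $G\cup A$ enters the swept region, so $z$ sees both $e_i$ and $e_{i+1}$. All triangles used lie within distance $t$ of $vv'$. ∎

## 4. Guarding the Long Edges

### 4.1 Rounded Weights

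Fix an integer $K\ge1000$ and a set $U$ of $2K$ equally spaced unit vectors. A *standard interval* has the form $[i2^s,i'2^s]$ with integers $i,i',s$ and $0<i'-i\le K$. An interval of length $\lambda>0$ lies in a standard interval of length at most $(1+5/K)\lambda$: choose $s$ with $(K-2)2^{s-1}<\lambda\le(K-2)2^s$ and round outwards.

For a bounded set $X$ and $u\in U$, let $\phi_u(X)$ be the infimum of the lengths of standard intervals containing $\{\langle u,x\rangle:x\in X\}$. The *rounded weight* of $X$ is
$$\omega(X)=\max_{u\in U}\phi_u(X).$$
Every edge satisfies $(1-1/K)|e|\le\omega(e)\le(1+5/K)|e|$. From now on, $T^*$ is a triangulation that minimizes $\sum_{e\in T^*}\omega(e)$. Thus
$$w(T^*)\le(1+7/K)\,\mathrm{OPT}.\tag{1}$$
The weights $\omega$ and the triangulation $T^*$ occur only in the analysis.

**Proposition 4.1.** *There is a number $D=O(K^{22})$ with the following property. Let $\tau$ be a square of side $t$, and let $A\subseteq T^*$ consist of edges longer than $(1+1/K)t$. Then there is a set $Y\subseteq A$ of at most $D$ edges such that every edge of length at most $t$ that has an endpoint in $\tau$ and crosses an edge of $A$ also crosses an edge of $Y$.*

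The proof occupies the rest of this section. We choose the unit of length so that $t=1$, scaling the standard intervals along with it. Let $Y\subseteq A$ be inclusion-minimal with the required crossing property. Each $e\in Y$ then has a *witness*: an edge of length at most 1, with an endpoint in $\tau$, that crosses $e$ and no other edge of $Y$. We derive a contradiction if $|Y|$ exceeds a large constant times $K^{22}$.

### 4.2 A Narrow Sleeve

Let $g$ be the one among the grid spacings $2^s$ that lies in $(1/(20K),1/(10K)]$. A standard interval of length at least $0.1$ has its endpoints at multiples of $g$. Put $\delta=c/K^2$, for a sufficiently small absolute constant $c>0$.

Orient each edge of $Y$ from the crossing with its witness towards its farther endpoint. By the pigeonhole principle, $\Omega(\delta^3|Y|)$ of these edges have their crossings in one disk of radius $\delta/100$ and their directions within $\delta/100$ of one direction. Call them *marked*. Choose coordinates in which this direction points up and the $y$-axis passes through the center of the disk.

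A vector $u\in U$ is *steep* if it is within $45^\circ$ of the upward direction. The *grid lines* are the lines that bound the projections onto steep vectors at multiples of $g$. They have slope at most 1 in absolute value. The *height* of a grid line is the $y$-coordinate at which it meets the $y$-axis. A range of bounded length contains $O(K^2)$ heights. We can therefore put the origin between $0.22$ and $0.28$ above the center of the disk so that no height is within $5\delta$ of $-3$, $0$, or $3$, and no point of $S$ lies on the $x$-axis.

Each marked edge now reaches above $y=0.2$ and below $y=-0.2$, and it satisfies $|x|\le\delta/50$ in between. Let $\sigma$ be the part of the $x$-axis between the outermost marked edges. The edges of $T^*$ that meet $\sigma$ are the *rungs*, and the triangles between consecutive rungs form the *sleeve*. The sleeve is bounded by the two outermost rungs, a *lower chain*, and an *upper chain*. Repeated occurrences of a point on a chain count as different vertices.

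Since rungs do not cross the outermost marked edges, they lie in the region
$$R=\{(x,y):|x|\le\delta(1+|y|)\}.$$
For $|y_0|\le3$, a point of $R$ with $y\ge y_0$ is strictly above all grid lines of height less than $y_0-5\delta$. Symmetrically, a point of $R$ with $y\le y_0$ is strictly below all grid lines of height greater than $y_0+5\delta$.

The *lower lines* are the grid lines with height in $(-3,0)$. The *class* $\kappa(q)$ of a point $q$ is the set of lower lines on or above which $q$ lies. There are $O(K^4)$ classes, and the points of each class form a convex set. The lines of one direction have vertical spacing at most $\sqrt2g$, so we obtain the following facts.

- **(a)** The segment $\sigma$ is above all grid lines of negative height. The segment $\sigma$ and all lower vertices are below all grid lines of positive height.
- **(b)** A lower vertex of nonempty class has $y>-3$ and is above all grid lines of height less than $-3$. A lower vertex of empty class has $y<-2$.
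- **(c)** Two lower vertices of the same nonempty class have distance at most $2g$.
- **(d)** A lower vertex whose class is contained in the class of the lower endpoint of a marked edge has $y<-0.15$.

Let $\omega^*(X)$ be the maximum of $\phi_u(X)$ over the steep vectors $u$. Suppose that a finite set $X\subseteq R$ has vertical extent $V$ and contains a point with $|y|\le3$. Its horizontal extent is at most $2\delta(4+V)$. Hence $\phi_u(X)\le0.75V+0.01$ when neither $u$ nor $-u$ is steep, and
$$|\omega^*(X)-V|\le\frac{V+1}{100},\qquad \omega(X)\le\max\{\omega^*(X),0.1\}.\tag{2}$$

### 4.3 Exchanging Rungs

**Lemma 4.2 (The Exchange Lemma).** *There are no lower vertices $a,b$ of nonempty class, with at least one vertex between them, such that*

1. *the segment $ab$ crosses all rungs at the vertices between $a$ and $b$;*
2. *each such vertex $q$ has $y\le-0.15$ and $\kappa(q)\subseteq\kappa(a)\cap\kappa(b)$;*
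3. *one of these rungs ends at least $0.15$ higher than both $a$ and $b$.*

*Proof.* Suppose that $a$ and $b$ exist. By condition 1, $ab$ runs through consecutive triangles of the sleeve, so it is an edge and crosses exactly the stated rungs. It splits these triangles into an upper and a lower comb. Define
$$f(z)=\omega^*(\{a,b,z\}).$$
This function is quasi-convex, because the standard intervals of at most a given length that contain the projection of $ab$ have an interval as their union.

Consider a crossed rung $pq$, with upper endpoint $p$. Its vertical extent is at least $0.15$, so $\langle u,p-q\rangle>0.1$ for every steep $u$. A shortest standard interval containing its projection onto $u$ therefore corresponds to a strip between two grid lines. The top line passes above a point of $\sigma$, so it has positive height and is above $a$ and $b$ by (a). The bottom line has negative height. It either belongs to $\kappa(q)$ or has height less than $-3$. In both cases $a$ and $b$ are on or above it, by condition 2 and (b). The strip thus contains $a$ and $b$, and
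$$f(p),\,f(q)\le\omega(pq),\qquad 0.1<\omega(pq).\tag{3}$$

Every upper tip has a larger projection onto each steep vector than the point where its rung crosses $ab$. Every lower tip has a smaller one. Hence, if $z,z'$ are vertices of the same comb, the projection of $\{a,b,z,z'\}$ spans the same interval as that of $\{a,b,z\}$ or that of $\{a,b,z'\}$. With (2), this gives
$$\omega(zz')\le\max\{f(z),f(z'),0.1\}.\tag{4}$$

Remove the crossed rungs, insert $ab$, and triangulate both combs by Lemma 3.1. Let $p^*$ and $q^*$ be the unassigned tips of the upper and the lower comb. The crossed rungs form a tree on the tips. Root it at $q^*$, and give every other tip the rung that leads towards the root. By (3) and (4), each new diagonal has rounded weight at most that of the rung given to its tip.

The rung given to $p^*$ is left over to pay for $ab$. Let $V<3$ be the vertical extent of $ab$. By condition 3 and (2),
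$$f(p^*)\ge0.99(V+0.15)-0.01>1.01V+0.01\ge\omega^*(ab).$$
By (2) and (3), the leftover rung has larger rounded weight than $ab$. This contradicts the choice of $T^*$. ∎

### 4.4 Tame Chains

A part of the lower chain is *tame* if all its vertices have empty class, or if all have the same class and the angle of the sleeve at each of its inner vertices is at least $\pi$.

**Lemma 4.3.** *Among any $N$ marked edges, there are $\Omega(N/K^8)$ such that the lower chain between the first and the last of them is tame.*

*Proof.* We begin with an observation. Let $a,q,b$ be lower vertices in this order. Let the last rung at $a$ and the first rung at $b$ meet $\sigma$ in $a'$ and $b'$. A rung at $q$ enters the quadrilateral $aa'b'b$ through $a'b'$, and it crosses neither $aa'$ nor $bb'$. So either $q$ lies in the quadrilateral, or all rungs at $q$ cross $ab$. This has two consequences.

- If some lower line has $a$ and $b$ on or above it, and all vertices between them strictly below it, then condition 1 of Lemma 4.2 holds.
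- If $\kappa(a)=\kappa(b)$, then $\kappa(q)$ is comparable with $\kappa(a)$ under inclusion. For if $q$ is in the quadrilateral, then $\kappa(q)\supseteq\kappa(a)$ by (a). Otherwise a point of class $\kappa(a)$ lies between $q$ and $\sigma$ on a rung, and then $\kappa(q)\subseteq\kappa(a)$.

Cut the lower chain at the first and the last vertex of each class, and regard each cut vertex as a piece by itself. There are $O(K^4)$ pieces. By the second consequence, the classes within each piece are totally ordered. Select $\Omega(N/K^8)$ of the given edges whose lower endpoints lie in one piece and have one class $\kappa$.

*Larger classes.* Suppose that the piece has vertices of class larger than $\kappa$ on both sides of the lower endpoint of a selected edge. Let $a$ and $b$ be the nearest ones. Since their classes are comparable, some line belongs to $\kappa(a)\cap\kappa(b)$ but not to $\kappa$. This gives condition 1 of Lemma 4.2. Condition 2 follows from (d), and the selected edge gives condition 3. This is impossible.

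Larger classes therefore occur in at most one gap between consecutive selected edges. After discarding at most half of the selected edges, all classes between the first and the last one are contained in $\kappa$. If $\kappa$ is empty, we are done. Otherwise all these vertices have $y<-0.15$ by (d), so condition 3 holds automatically in the next two steps.

*Smaller classes.* A maximal run of vertices with class smaller than $\kappa$ is bounded by two vertices $a,b$ of class $\kappa$. The classes in the run are totally ordered, so all of them miss a common line of $\kappa$. This contradicts Lemma 4.2. Hence all vertices have class $\kappa$.

*Angles.* Suppose that an inner vertex $q$, with neighbors $a$ and $b$, has an angle below $\pi$. The rungs at $q$ reach $\sigma$, so they leave the triangle $aqb$ across $ab$. This again contradicts Lemma 4.2. ∎

*Proof of Proposition 4.1.* The setting is symmetric in the two chains, so Lemma 4.3 also holds for the upper chain, with the grid lines of height in $(0,3)$. If $|Y|$ exceeds a large constant times $\delta^{-3}K^{16}=O(K^{22})$, two applications give marked edges $e,e',e''$, in this order, such that both chains between $e$ and $e''$ are tame.

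Follow the witness of $e'$ in both directions from its crossing with $e'$. It crosses neither $e$ nor $e''$, so in each direction it reaches one of the two chains. It stays in the strip $|y|<2$, so by (b) it cannot reach a chain of empty class. It cannot reach the same chain twice, since it would cut off a polygon with at most two angles below $\pi$. So it joins the two chains, and both have nonempty class. By (c), its length is at least $|e'|-4g>1$, a contradiction. ∎

## 5. Completing a Plane Graph

We now show that short edges, however badly chosen, do little harm at larger scales.

**Lemma 5.1 (The Completion Lemma).** *There is an absolute integer constant $C\ge14$ with the following property. Let $T$ be a triangulation, let $G$ be a plane graph with edges of length at most $t$, and let $A\subseteq T$ be a set of edges not crossed by $G$. If $k$ edges of $T\setminus A$ are longer than $t$, then $G\cup A$ extends to a triangulation in which at most $Ck$ edges outside $A$ are longer than $Ct$.*

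*Proof.* We keep all edges of $T$ that are not crossed by $G$. At most $k$ of them are outside $A$ and longer than $t$. Every other edge of $T$ is cut into pieces by $G$. Its two end pieces are *stubs*, and the others are *links*. A stub is *bad* if it is longer than $t$. There are at most $2k$ bad stubs.

*Combs.* Draw $G$, the kept edges, and the stubs. At each point of $S$, all edge directions of $T$ are present. Hence every bounded face $F$ is convex, and each point of $S$ on its boundary is a corner with an angle below $\pi$. Call these corners *real*.

Between consecutive real corners $p,p'$, the boundary of $F$ consists either of a whole edge, or of part of an edge of $G$ together with one or two stubs. In the second case we draw $pp'$, unless $p=p'$. Along each side of each edge of $G$, the parts cut off in this way, together with the faces that have only one real corner, form a comb. What remains of $F$ is the convex hull $F'$ of its real corners.

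An edge $pp'$ can be longer than $3t$ only if one of its stubs is bad. Triangulate each comb by Lemma 3.1, with $f$ the distance from its base edge. The diagonal assigned to a tip $p$ has length at most $2f(p)+t$, which exceeds $3t$ only if the stub at $p$ is bad. So far, we have created $O(k)$ edges longer than $3t$. It remains to triangulate the polygons $F'$ that have at least four corners.

*Sliding.* For each side $s$ of $F$ that lies on $G$, choose a point $x_s$ as follows. If $s$ has a real endpoint, take it. Otherwise, if an adjacent stub is not bad, take its real endpoint. Otherwise take the midpoint of $s$ and call it *auxiliary*. There are at most $2k$ auxiliary points in total. The real corners and auxiliary points of $F$ are the corners of a convex polygon $F''$.

The links cut $F$ into *cells*. Each cell has $O(1)$ corners and lies in a triangle of $T$ whose interior is met by $G$. Move every non-real cell corner on a side $s$ to $x_s$. Corners move by at most $2t$, and their cyclic order is weakly preserved. The images of the cells that do not degenerate therefore subdivide $F''$. Triangulate these images arbitrarily.

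Call a resulting triangle *small* if its diameter is at most $7t$. We claim that, over all faces, only $O(k)$ triangles are not small. Such a triangle comes from a cell of diameter greater than $3t$, which lies in a triangle of $T$ of diameter greater than $3t$. An edge of $G$ through this triangle either crosses two sides, one of which is longer than $3t/2$, or runs from a vertex across the opposite side, which is then longer than $2t$. So there are at most $2k$ such triangles of $T$. Their cells are of four kinds:

- cells between two edges of $G$ that enter the triangle at the same vertex, which have diameter at most $2t$;
- at most six other cells that contain a vertex of the triangle;
- at most one cell that contains no vertex and touches all three sides;
- quadrilaterals bounded by two links and two parts of $G$, whose images degenerate.

This proves the claim.

*Removing the auxiliary points.* The edges between auxiliary points form outerplanar graphs, so only $O(k)$ triangles have two or more auxiliary corners. The small triangles with exactly one auxiliary corner form maximal fans around the auxiliary points. Consecutive fans around a point are separated by a triangle that is not small or has a second auxiliary corner. Hence there are $O(k)$ fans.

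A fan of $r$ triangles has $r+1$ real corners, and their convex hull lies within the fan. Replace the fan by a triangulation of this hull, which has $r-1$ triangles of diameter at most $14t$. Keep the small triangles without auxiliary corners, and complete the result to a triangulation of $F'$. Since $F'$ needs no more triangles than $F''$, the completion adds $O(k)$ triangles in total. Every diagonal longer than $14t$ belongs to one of these. ∎

**Lemma 5.2.** *In the situation of Lemma 5.1, let $t'>Ct$. Then $G\cup A$ extends to a triangulation by a set $N$ of new edges with*
$$\sum_{e\in N,\ |e|>Ct}\min\{|e|,t'\}\ \le\ 2C^3\sum_{e\in T\setminus A,\ |e|>t}\min\{|e|,t'\}.$$

*Proof.* Let $s_i=C^it$, and let $k_i$ be the number of edges of $T\setminus A$ longer than $s_i$. Start with $G_0=G$. Apply Lemma 5.1 to $T$, $G_i$, $A$, and $s_i$, and let $G_{i+1}$ consist of the edges of length at most $s_{i+1}$ in the resulting triangulation. Then $G_{i+1}$ contains $G_i$, does not cross $A$, and satisfies $m-|G_{i+1}\cup A|\le Ck_i$.

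The sequence ends in a triangulation, in which at most $Ck_i$ new edges are longer than $s_{i+1}$. The left side is thus at most
$$\sum_{i:\,s_{i+1}<t'}Ck_is_{i+2}=C^3\sum_{i:\,s_{i+1}<t'}k_is_i.$$
An edge $e\in T\setminus A$ contributes at most $2\min\{|e|,t'\}$ to the last sum, and nothing if $|e|\le t$. ∎

## 6. The Algorithm

### 6.1 Tiles, Blocks, and Rules

Put $\Lambda=2C+2$. Let $M\ge\max\{500,2\Lambda\}$ be an integer, and let $K=2M$. Let $\Delta\le\mathrm{OPT}$ be the side of a smallest axis-parallel square containing $S$. The scales are
$$t_j=M^jt_0,\qquad t_0=\Bigl(1+\frac iM\Bigr)\frac{\Delta}{Mn},$$
with $i$ random in $\{0,\dots,M-1\}$. The last level $J$ is the first one with $t_J\ge2\Delta$. All random choices are uniform and independent, and we remove them in Section 7.

The *tiles* of level $j$ are the half-open squares of the grid $t_j\mathbb Z^2$. For each level $1\le j\le J$, choose a random multiple $\alpha_j$ of $t_{j+1}$ in $[0,t_{j+2})$ and a random multiple $\beta_j$ of $t_{j-1}$ in $[0,t_{j+1})$. Take the half-open squares of the grid $(\alpha_j,\alpha_j)+t_{j+2}\mathbb Z^2$. Translating such a square by $(\beta_j,\beta_j)$ gives a *block* of level $j$. Shrinking the untranslated square by $5t_{j+1}$ on every side gives the *core* of this block. A core is a union of tiles of level $j-1$ and has distance at least $4t_{j+1}$ from the boundary of its block. It does not depend on $\beta_j$.

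The *anchor* of an edge is its lexicographically smaller endpoint. A *rule* $Z$ of level $j$ gives each tile of level $j$ a list of at most $D$ edges. An edge is *$Z$-allowed* if it has length at most $t_j$ and crosses no edge in the list of the tile containing its anchor.

By default, a tile of level $j-1$ *inherits* the list of the tile of level $j$ that contains it. A *refinement* of $Z$ in a block $Q$ gives new lists of at most $D$ edges to the tiles of level $j-1$ in the core of $Q$. We require that every edge allowed by the new lists is also $Z$-allowed. Inheriting is one possible refinement.

To *saturate* a plane graph at level $j$, color the tiles periodically with $4\times4$ colors and process the colors in turn. For each tile, go through the $Z$-allowed edges anchored there in lexicographic order, and add each one that crosses no present edge. Tiles of the same color do not interact. Whether an edge is added therefore depends only on the graph and the lists within distance $100t_j$ of its anchor.

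Let $\bar w(e)$ be $|e|$ rounded up to a multiple of $t_0$. The *profit* of an edge of length at most $t_j$ at level $j$ is $\Lambda t_j-\bar w(e)$, which is positive.

### 6.2 The Recursion

For each rule $Z$ of level $j$ we define a graph $G_j(Z)$. The graph $G_0(Z)$ is the saturation of the empty graph. For $j\ge1$, we evaluate each refinement $Y$ in each block $Q$ as follows.

1. Let $Z[Y]$ be the rule of level $j-1$ that uses $Y$ in the core of $Q$ and inherits elsewhere. Let $G=G_{j-1}(Z[Y])$.
2. Take the subgraph of $G$ induced by the points within distance $2t_{j-1}$ of $Q$. Let $H$ be the union of its components that have a vertex within distance $t_{j-1}$ of $Q$. Then $H$ contains all points of $S$ in $Q$ and all edges of $G$ that meet $Q$.
3. Call an edge *eligible* if it is $Z$-allowed, lies in $Q$, and neither belongs to nor crosses $G$. If $H$ has at most $h$ components, let $X$ be a most profitable non-crossing set of eligible edges. It is found by Proposition 3.2, with profit zero for all other edges. Otherwise let $X=\emptyset$.
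4. The *value* of $Y$ is the total profit, at level $j$, of $X$ and of the edges of $G$ anchored in $Q$.

The threshold $h=O(D^2M^6)$ is fixed in Lemma 6.2. Let $Y_Q$ be the lexicographically first refinement of maximum value, and let $X_Q$ be its set $X$. Let $Z'$ be the rule of level $j-1$ that uses all the refinements $Y_Q$ at once. We define $G_j(Z)$ as the saturation of
$$G_{j-1}(Z')\cup\bigcup_QX_Q .$$

**Lemma 6.1.** *The graph $G_j(Z)$ is a maximal plane graph of $Z$-allowed edges. Whether it contains an edge depends only on the lists of the tiles within distance $2t_{j+2}$ of the anchor. For $j\ge1$, its profit is at least the sum of the values of the refinements $Y_Q$.*

*Proof.* We use induction on $j$, the case $j=0$ being clear. The edges of $G_{j-1}$ anchored within distance $t_{j+1}$ of a block $Q$ depend only on lists within distance $3t_{j+1}$ of $Q$. They are therefore unaffected by refinements in other blocks. In particular, $G_{j-1}(Z')$ and $G_{j-1}(Z[Y_Q])$ agree near $Q$.

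It follows that the union above is plane and that its profit is the sum of the values. Its edges are $Z$-allowed by the definition of a refinement. Saturation makes it maximal and does not lower the profit. The radius of dependence is at most $\sqrt2\,t_{j+2}+3t_{j+1}+100t_j\le2t_{j+2}$. ∎

The output is $G_J(Z_J)$, where $Z_J$ has only empty lists. Every edge is $Z_J$-allowed, so the output is a triangulation.

### 6.3 Analysis of the Recursion

For $1\le j\le J$, let $A_j$ be the set of edges $e\in T^*$ with $(1+1/K)t_{j-1}<|e|\le t_j$ that lie in a core of level $j$, at distance more than $t_{j-1}$ from its boundary. We write $A_{\ge j}$ and $A_{>j}$ for the corresponding unions. Let $B$ be the set of edges of $T^*$ that are longer than $t_0$ and lie in no $A_j$.

The ranges $(t_j,(1+1/K)t_j]$ are disjoint for different pairs $(i,j)$. So a given edge has its length in such a range with probability at most $1/M$. An edge of length at most $t_j$ fails the condition on cores for only $O(1)$ of the $M$ values of $\alpha_j$. Hence
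$$\mathbb E\,w(B)=O(1/M)\,w(T^*).\tag{5}$$

Starting from $Z_J$, we define the *true rules*. To obtain $Z_{j-1}$ from $Z_j$, give each tile of level $j-1$ in a core of level $j$ the list that Proposition 4.1 provides for $A_{\ge j}$ and $t=t_{j-1}$. All other tiles inherit. Downward induction shows:

$(\ast)$ *The lists of $Z_j$ are subsets of $A_{>j}$, and an edge of length at most $t_j$ is $Z_j$-allowed if and only if it crosses no edge of $A_{>j}$.*

In the cores, the induction step is Proposition 4.1. Outside the cores, it holds because an edge of length at most $t_{j-1}$ anchored there cannot reach an edge of $A_j$. By $(\ast)$, the new lists form a refinement in each block, which we call the *true refinement*. Write $G_j=G_j(Z_j)$.

**Lemma 6.2.** *For a suitable $h=O(D^2M^6)$, the graph $H$ of every true refinement has at most $h$ components.*

*Proof.* As in Lemma 6.1, the graph $G$ in Step 1 agrees with $G_{j-1}$ near $Q$. The region within distance $t_{j-1}$ of $Q$ meets $O(M^6)$ tiles of level $j-1$. Cut each of them into nine equal squares, and cut these along the lines through the edges in its list. This gives $O(D^2)$ convex parts per tile, including those of lower dimension.

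The segment between two points of $S$ in the same part splits into $Z_{j-1}$-allowed edges of length at most $t_{j-1}/2$. By $(\ast)$, Lemma 6.1, and Lemma 3.3 with $A=A_{\ge j}$, the two points are joined in $G_{j-1}$ within distance $t_{j-1}$ of this segment. So each part accounts for at most one component of $H$. ∎

The graph $G_j\cup A_{>j}$ is plane. We charge a penalty for each edge that it lacks, and define
$$\Psi_j=\bar w(G_j)+\Lambda t_j\bigl(m-|G_j|-|A_{>j}|\bigr).$$
Up to a term that does not depend on $G_j$, this is minus the profit of $G_j$.

**Lemma 6.3.** *For $1\le j\le J$,*
$$\mathbb E\,\Psi_j\le\mathbb E\Bigl[\Psi_{j-1}+\bar w(A_j)+2C^3\Lambda\sum_{e\in B,\ |e|>t_{j-1}}\min\{|e|,t_j\}\Bigr].$$

*Proof.* Fix all random choices except $\beta_j$. This determines the sets $A_1,\dots,A_J$, the true rules, and $G_{j-1}$. Apply Lemma 5.2 with $T=T^*$, $G=G_{j-1}$, $A=A_{\ge j}$, $t=t_{j-1}$, and $t'=t_j$. We obtain a set $N$, independent of $\beta_j$, with $|N|=m-|G_{j-1}|-|A_{\ge j}|$.

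Let $N'$ consist of the edges of $N$ that have length at most $t_j$ and lie within a block. The edges of $A_j\cup N'$ are non-crossing, and by $(\ast)$ each is eligible for the true refinement in its block. By Lemmas 6.1 and 6.2, the profit of $G_j$ is at least that of $G_{j-1}\cup A_j\cup N'$. Thus
$$\Psi_j\le\bar w(G_{j-1})+\bar w(A_j)+\bar w(N')+\Lambda t_j|N\setminus N'|.$$

An edge $e\in N$ longer than $t_j$ contributes $\Lambda t_j$ to the last two terms. Any other edge $e\in N$ is cut by a block boundary with probability at most $2(|e|+t_{j-1})/t_{j+1}$. Since $M\ge2\Lambda$, its expected contribution is at most $2(|e|+t_{j-1})$.

Hence an edge of length at most $Ct_{j-1}$ contributes at most $\Lambda t_{j-1}$ in expectation, which is paid by the penalty in $\Psi_{j-1}$. A longer edge contributes at most $\Lambda\min\{|e|,t_j\}$. Lemma 5.2 bounds the sum of these terms, because the edges of $T^*\setminus A_{\ge j}$ longer than $t_{j-1}$ belong to $B$. ∎

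## 7. The Approximability of MWT

**Theorem 7.1.** *There is a deterministic algorithm that, given $S$ and $0<\varepsilon<1$, finds a triangulation of weight at most $(1+\varepsilon)\,\mathrm{OPT}$. Its running time is $n^{O(\varepsilon^{-50})}$ times a polynomial in the length of the input.*

*Proof.* We have $\Psi_J=\bar w(G_J)$ and $\Psi_0\le\Lambda t_0m=O(\mathrm{OPT}/M)$. The sets $A_j$ are disjoint, so $\sum_j\bar w(A_j)\le w(T^*)+mt_0$. Every edge $e$ satisfies
$$\sum_{j:\,t_{j-1}<|e|}\min\{|e|,t_j\}\le3|e|.$$
Summing Lemma 6.3 over all levels and using (1) and (5), we get
$$\mathbb E\,\bar w(G_J)\le w(T^*)+O(\mathrm{OPT}/M)+O(\mathbb E\,w(B))\le\bigl(1+O(1/M)\bigr)\mathrm{OPT}.$$
A suitable $M=O(1/\varepsilon)$ makes this at most $(1+\varepsilon)\,\mathrm{OPT}$.

Since $M^J\le2M^2n$, the random choices have at most $M(2M^2n)^3$ outcomes. We try all of them and return a triangulation with the smallest value of $\bar w\ge w$.

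For one outcome, we evaluate the recursion by dynamic programming. By Lemma 6.1, membership of an edge in $G_j(Z)$ depends on the lists of $O(M^4)$ tiles, so level $j$ needs a table with $n^{O(DM^4)}$ entries. An entry involves $O(1)$ blocks. Each block has $n^{O(DM^6)}$ refinements, and each refinement is evaluated in time $n^{O(h)}$ from the table of level $j-1$. The exponent is $O(D^2M^6)=O(M^{50})$. All length tests compare squares of lengths with rational numbers, and all profits are rational, so no sums of radicals have to be compared. ∎

The error cannot be made to decrease like any power of $n$.

**Theorem 7.2.** *For every fixed $\gamma>0$, it is NP-hard to approximate the MWT of $n$ points within a factor of $1+n^{-\gamma}$.*

*Proof.* The reduction of Mulzer and Rote [2008, proof of Theorem 8.1] produces sets $S$ of $n$ points in a disk of radius $\rho=n^{O(1)}$ around the origin, with an additive gap of $0.0007$ in OPT between satisfiable and unsatisfiable instances. We may take $\rho$ to be a positive integer. We pad $S$ with a tiny, distant cluster.

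Choose $z=(100n^2\rho,y)$, with an integer $0\le y\le n^2$, on no line through two points of $S$. Let $p_1,\dots,p_r$ be the points of $S$ on the hull edges visible from $z$, in order. Add the points $z_1,z_2=z\pm(0,\eta)$ and $z+(\eta,0)$, and $n^c$ further points inside their triangle. Here $c$ is a constant. The number $\eta>0$ has polynomial bit length and is so small that the triangle meets no line through two points of $S$. Call the new set $S'$, and call an edge *long* if it joins $S$ to the cluster.

In every triangulation of $S'$, the long edges form a sleeve, and each of $p_1,\dots,p_r,z_1,z_2$ is incident to one of them. So there are at least $r+1$ long edges. If there are exactly $r+1$, the chains of the sleeve are $p_1\dots p_r$ and $z_1z_2$, and the triangulation contains a triangulation of $S$.

Conversely, every triangulation of $S$ extends with $r+1$ long edges, and any one $p_i$ can be chosen as the point that receives two of them. Each long edge has length $|z|\pm2\rho$, and $\mathrm{OPT}(S)\le6n\rho$. An additional long edge is therefore never worthwhile, and
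$$\mathrm{OPT}(S')=\mathrm{OPT}(S)+\sum_{i=1}^r|zp_i|+\min_i|zp_i|\pm O\bigl((n^c+n)\eta\bigr).$$
We make the error term smaller than $10^{-5}$. The value $\mathrm{OPT}(S')$ is bounded by a polynomial in $n$ that does not depend on $c$. For large $c$, a $(1+|S'|^{-\gamma})$-approximation of it therefore determines $\mathrm{OPT}(S)$ to within $10^{-4}$. ∎

## 8. Conclusion

### 8.1 Running Time

We have not tried to optimize the exponent in Theorem 7.1, and the algorithm is not practical. Most of the exponent comes from the pigeonhole arguments behind Proposition 4.1.

### 8.2 Open Problems

Our scheme does not run in time $f(\varepsilon)\,n^{O(1)}$, and Theorem 7.2 does not exclude such a running time. The algorithm guesses the guarding edges exactly. An efficient scheme along these lines would have to select them from a much smaller set of candidates.

It would also be interesting to treat instances with prescribed edges, such as polygons with holes. There the exchanges of Section 4 may be blocked, and Proposition 4.1 does not apply as it stands.
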